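\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ag}{AG}
\DeclareMathOperator{\pg}{PG}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Caps Beyond the Exponent $2/3$\\ over All Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Products of Bose's quadric (1947) give caps of size $q^{2n/3}$ in $\ag(n,q)$ and $\pg(n,q)$, and the exponents of the later constructions tend to $2/3$ as $q$ grows. We show that $2/3$ can be exceeded by an absolute constant over all finite fields at once. Over every field of sufficiently large characteristic we obtain caps of size $q^{5n/7}$ in all large dimensions. The proof has two parts. First, the growth rate of caps is exactly the minimum of the growth rates for the individual equations that describe collinearity. Second, a construction for one equation can be moved from one characteristic to another. It also follows that, for large primes $p$, the true exponent is determined up to $o(1)$ by the splitting of $p$ in totally complex number fields, and that the exponent over $\F_{3^k}$ tends to that of ternary cap sets as $k$ runs through the primes.
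\end{abstract}

\section{Introduction and Overview}

A \emph{cap} is a set of points in an affine or projective space no three of which are collinear. Let $C_{n,q}$ be the size of the largest cap in $\ag(n,q)=\F_q^n$, where $q\geq 3$ is a prime power. Products of affine caps are caps, so the \emph{exponent}
\[
 \mu(q)=\lim_{n\to\infty}\frac{\log_q C_{n,q}}{n}
\]
exists. Determining it is the basic asymptotic problem about caps. It is equivalent to determining the leading term of the redundancy of long linear codes of minimum distance four.

An elliptic quadric shows that $\mu(q)\geq 2/3$. In this paper we prove that $\inf_q\mu(q)>2/3$, and that $\mu(q)>5/7$ whenever the characteristic is large. No congruence or splitting condition on $q$ is needed.

Three distinct points $x$, $y$, $z$ are collinear if and only if
\begin{equation}\label{eq:triple}
 z-x=\lambda(y-x)
\end{equation}
for some $\lambda\in\F_q\setminus\{0,1\}$. A cap therefore has to avoid $q-2$ equations, and earlier constructions look for one quadric or one digit set that is good for all of them. We treat each equation by a construction of its own and then combine the results without loss in the exponent.

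\paragraph{Related Work.}
The bound $\mu(q)\geq 2/3$ goes back to Bose~\cite{bose}. Building on Edel and Bierbrauer~\cite{edel-bierbrauer}, Edel~\cite[Section~1]{edel} obtained caps with $q^4+q^2-1$ points in $\ag(6,q)$ for every $q\geq3$. Hence
\begin{equation}\label{eq:edel}
 \mu(q)\geq \tfrac16\log_q(q^4+q^2-1)>\tfrac23 .
\end{equation}
This lower bound is $2/3+O(q^{-2})$. Better bounds are known for some small fields. We will use Edel's bound~\cite[Section~5]{edel}
\begin{equation}\label{eq:three}
 \mu(3)\geq 0.7248,
\end{equation}
which has since been raised slightly; see~\cite{lu} and the references there. Elsholtz and Pach~\cite{elsholtz-pach} treated $q=5$. Elsholtz and Lipnik~\cite{elsholtz-lipnik} used digit sets with prescribed frequencies to improve~\eqref{eq:edel} for $q\in\{11,17,23,29,41\}$, reaching $\mu(23)\geq0.7007$. They asked for improved constructions for many primes, and their paper is our starting point. In the other direction, Ellenberg and Gijswijt~\cite{eg}, following Croot, Lev and Pach~\cite{clp}, proved that $\mu(q)<1$. For primes $p$ their bound has the form $1-\Theta(1/\log p)$.

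Several ideas below have earlier sources.
\begin{itemize}
\item Our reduction to one equation is a three-point counterpart of the theorem of Gargano, K\"orner and Vaccaro~\cite{gkv} on the capacity of a family of graphs. The device of linking consecutive blocks, so that the first and the last difference meet two different requirements, comes from that theory.
\item The frequency argument is due to Salem and Spencer~\cite{salem-spencer}. We use it in the ordered form found in~\cite{elsholtz-lipnik,eps,elsholtz-roth}.
\item Yekhanin~\cite{yekhanin} lifts finitely many fixed ratios $\lambda$ to real algebraic numbers, for specially chosen primes, and applies Behrend's construction~\cite{behrend}. Here every ratio has to be treated for every prime, and the main case is the one in which the lift has no real conjugate.
\item For the ratio $\sqrt{-1}$, Korsky~\cite{korsky} uses the fact that~\eqref{eq:triple} becomes a midpoint equation modulo a Gaussian prime of norm~$5$. We use reductions of this kind for all ratios.
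\end{itemize}

\paragraph{Overview of our Work.}
Section~\ref{sec:results} states the results and gives the construction that combines the equations. Section~\ref{sec:single} develops tools for a single equation, and Section~\ref{sec:proof} completes the proofs. Section~\ref{sec:triangles} relates caps to an open problem about triangles in the integer grid. Table~\ref{tab:comparison} compares the new bounds with~\eqref{eq:edel}.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c}
 \textbf{field size $q$} & \textbf{bound \eqref{eq:edel}} & \textbf{new lower bound for $\mu(q)$}\\\hline
 any prime power & $2/3+O(q^{-2})$ & $2/3+\varepsilon_0$\\
 power of a prime $p\to\infty$ & $2/3+o(1)$ & $0.7153\ldots-o(1)$\\
 $3^k$, with $k\to\infty$ prime & $2/3+o(1)$ & $\mu(3)-o(1)$\\
 $2^k$, with $k\to\infty$ prime & $2/3+o(1)$ & $0.6942\ldots-o(1)$
\end{tabular}
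\caption{Lower bounds for the exponent. The constant $\varepsilon_0>0$ is absolute.}
\label{tab:comparison}
\end{table}

\section{Results and Construction}\label{sec:results}

Logarithms without a base are natural. Put
\[
 \beta=\frac{\log 10}{\log 25}=0.7153\ldots>\frac57
 \qquad\text{and}\qquad \varphi=\frac{1+\sqrt5}{2}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $\varepsilon_0>0$ and $C$ such that the following holds for every prime power $q\geq3$.
\begin{enumerate}[(a)]
\item $\mu(q)\geq 2/3+\varepsilon_0$.
\item If $q$ is a power of the odd prime $p$, then $\mu(q)\geq\beta-C/\sqrt{\log p}$. In particular, if $p$ is sufficiently large, then $C_{n,q}\geq q^{5n/7}$ for all $n\geq n_0(q)$.
\item If $\ell$ is the least prime factor of an integer $k>1$, then
\[
 \Bigl(1-\frac1\ell\Bigr)\mu(q)\leq\mu(q^k)\leq\mu(q)
 \qquad\text{and}\qquad
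 \mu(2^k)\geq\Bigl(1-\frac1\ell\Bigr)\log_2\varphi .
\]
\end{enumerate}
\end{theorem}

An affine cap is also a projective cap, and its points, in homogeneous coordinates, are the columns of a parity-check matrix of a code of distance at least four. This gives the next statement.

\begin{corollary}
The lower bounds of Theorem~\ref{thm:main} hold for caps in $\pg(n,q)$. Over every field $\F_q$ of sufficiently large characteristic there are linear codes of every large length $N$ with minimum distance at least four and redundancy at most $1.4\log_q N$.
\end{corollary}

To describe the method we need some notation. Let $\lambda$ be an element of a commutative ring $R$. A solution $(x,y,z)$ of~\eqref{eq:triple} in an $R$-module is a \emph{$\lambda$-triple}. It is \emph{trivial} if $x=y=z$, and a set is \emph{$\lambda$-free} if it contains only trivial $\lambda$-triples. Translates and products of $\lambda$-free sets are $\lambda$-free. If $R$ is finite and non-zero and $r_n$ is the largest size of a $\lambda$-free subset of $R^n$, then Fekete's lemma allows us to define
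\[
 \nu(R,\lambda)=\lim_{n\to\infty}\frac{\log r_n}{n\log|R|}=\sup_{n\geq1}\frac{\log r_n}{n\log|R|}.
\]
For $\lambda\in\F_q\setminus\{0,1\}$ we write $\nu(\lambda)=\nu(\F_q,\lambda)$. This does not depend on the choice of the finite field containing $\lambda$, because $\F_q^n$ is a vector space over $\F_p(\lambda)$.

\begin{theorem}\label{thm:min}
For every prime power $q\geq3$,
\[
 \mu(q)=\min_{\lambda\in\F_q\setminus\{0,1\}}\nu(\lambda).
\]
\end{theorem}

The numbers $\nu(\lambda)$ are in turn governed by algebraic numbers. In what follows, $\theta\neq0,1$ is algebraic over $\Q$, and $P_\theta\in\Z[t]$ is its primitive minimal polynomial with positive leading coefficient. A \emph{reduction} of $\theta$ is a root $\lambda\neq0,1$ of $P_\theta$ in some finite field. We set
\[
 \tau(\theta)=\sup\{\nu(\lambda):\lambda\text{ is a reduction of }\theta\}.
\]

\begin{theorem}\label{thm:local}
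\begin{enumerate}[(a)]
\item We have $\beta\leq\tau(\theta)\leq1$ for all $\theta$, and $\tau(\theta)=1$ if $\theta$ has a real conjugate. For each $\varepsilon>0$, only finitely many $\theta$ satisfy $\tau(\theta)<1-\varepsilon$.
\item For an odd prime $p$, let $\tau_p$ be the infimum of $\tau(\theta)$ over all $\theta$ with a reduction in $\F_p$. Then, with an absolute constant $C$,
\[
 \tau_p-\frac{C}{\sqrt{\log p}}\leq\mu(p)\leq\tau_p .
\]
\end{enumerate}
\end{theorem}

So up to an error $\varepsilon+o(1)$, the exponent $\mu(p)$ depends only on which members of a fixed finite list of polynomials without real roots have a root modulo $p$. Every non-constant integer polynomial has roots modulo infinitely many primes, so we also get $\liminf_{p}\mu(p)=\inf_\theta\tau(\theta)$.

We now give the construction behind Theorem~\ref{thm:min}. Let $G=\F_q^m$, and let $f_1,f_2\colon G\to\Z/r\Z$ be two colourings. For $s=(s_0,\dots,s_L)\in(\Z/r\Z)^{L+1}$ consider
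\begin{equation}\label{eq:construction}
 S(s)=\bigl\{(x_1,\dots,x_L)\in G^L:\ f_2(x_j)+f_1(x_{j+1})=s_j\text{ for }0\leq j\leq L\bigr\},
\end{equation}
where $x_0=x_{L+1}=0$. Read from the left, each block prescribes the $f_1$-colour of the next one. Read from the right, it prescribes the $f_2$-colour. Thus one set of conditions serves both colourings.

\begin{proof}[Proof of Theorem~\ref{thm:min}]
For non-empty $\Lambda\subseteq\F_q\setminus\{0,1\}$, call a set $\Lambda$-free if it is $\lambda$-free for all $\lambda\in\Lambda$, and define $\nu(\Lambda)$ as above. Then $\mu(q)=\nu(\F_q\setminus\{0,1\})$, and this is clearly at most each $\nu(\lambda)$. By induction it suffices to prove
\[
 \nu(\Lambda_1\cup\Lambda_2)\geq\nu:=\min\{\nu(\Lambda_1),\nu(\Lambda_2)\}.
\]

Let $\varepsilon>0$ and let $m$ be large. For $i=1,2$, the group $G=\F_q^m$ contains a $\Lambda_i$-free set of density at least $\delta=|G|^{\nu-1-\varepsilon}$. Take $r=\lfloor\delta^{-1}\log|G|\rfloor+1$ independent random translates of this set. The expected number of uncovered points is at most $|G|\exp(-\delta r)<1$. Hence there are colourings $f_i\colon G\to\Z/r\Z$ all of whose colour classes are $\Lambda_i$-free. Moreover, $r\leq|G|^{1-\nu+2\varepsilon}$ for large $m$.

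Let $(x,y,z)$ be a non-trivial $\lambda$-triple in one of the sets~\eqref{eq:construction}. Suppose that $\lambda\in\Lambda_1$, and let $j$ be the first index for which $x_j,y_j,z_j$ are not all equal. Then $x_{j-1}=y_{j-1}=z_{j-1}$, and so $f_1(x_j)=f_1(y_j)=f_1(z_j)$. But $(x_j,y_j,z_j)$ is a non-trivial $\lambda$-triple, a contradiction. If $\lambda\in\Lambda_2$, the same argument applies to the last such index and to $f_2$. So every $S(s)$ is $(\Lambda_1\cup\Lambda_2)$-free.

The sets $S(s)$ partition $G^L$, so one of them has at least $|G|^L/r^{L+1}$ elements. Therefore
\[
 \nu(\Lambda_1\cup\Lambda_2)\geq1-\frac{L+1}{L}(1-\nu+2\varepsilon).
\]
Now let $L\to\infty$ and $\varepsilon\to0$.
\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item Theorem~\ref{thm:min} also concerns upper bounds: nothing can be gained in the exponent by using several of the equations~\eqref{eq:triple} together.
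\item In all our results the field is fixed and the dimension tends to infinity. We make no claim about a fixed small dimension.
\item The constants are effective, but $\varepsilon_0$ is tiny and the characteristic needed for $5/7$ is very large.
\item The value $\beta$ comes from ten digits in $\F_5^2$, and we do not expect it to be optimal. Larger digit sets modulo $5$ have been announced in~\cite{elsholtz-roth}. We do not use them.
\end{enumerate}
\end{remark}

\section{Approaches for Avoiding a Single Equation}\label{sec:single}

Exchanging two of the points in~\eqref{eq:triple} gives $\nu(\lambda)=\nu(1-\lambda)=\nu(1/\lambda)$. The minimal polynomials of $1-\theta$ and $1/\theta$ are $\pm P_\theta(1-t)$ and $\pm t^{\deg P_\theta}P_\theta(1/t)$, so
\begin{equation}\label{eq:symmetry}
 \tau(\theta)=\tau(1-\theta)=\tau(1/\theta).
\end{equation}

\subsection{Ordered Digit Sets}

The \emph{type} of a vector in $D^n$ records how often each digit $d\in D$ occurs in it.

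\begin{lemma}\label{lem:digits}
Let $D$ be a finite, linearly ordered subset of a module. Suppose that there is one position such that, in every non-trivial $\lambda$-triple in $D$, the entry in this position is larger than at least one of the other two entries. Then the vectors of any one type form a $\lambda$-free subset of $D^n$. In particular, $D^n$ has a $\lambda$-free subset of size at least $|D|^n/(n+1)^{|D|}$.
\end{lemma}

\begin{proof}
Suppose that three vectors of the same type form a non-trivial triple. Call a coordinate active if its three entries are not all equal, and let $d$ be the smallest digit that occurs in an active coordinate. The vector in the distinguished position does not have $d$ in any active coordinate, while one of the other two vectors does. In the remaining coordinates the three vectors agree. Hence their types differ, a contradiction. Finally, there are at most $(n+1)^{|D|}$ types.
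\end{proof}

The hypothesis holds for every finite $D\subseteq\R$ and every real $\lambda\neq0,1$, since the position of the middle point depends only on $\lambda$.

\begin{lemma}\label{lem:cyclic}
\begin{enumerate}[(a)]
\item For integers $N\geq2$ and $b\geq1$ we have $\nu(\Z/N\Z,-b)\geq1-\log(b+1)/\log N$.
\item If $N\geq3$ is odd, or if $N\geq12$, then $\nu(\Z/N\Z,-1)\geq\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The equation is $z+by=(b+1)x$. For digits in $\{0,\dots,\lceil N/(b+1)\rceil-1\}$, both sides lie in $[0,N-1]$. So the congruence is an equation in $\Z$, and Lemma~\ref{lem:digits} applies.

(b) For $N=3$ this follows from~\eqref{eq:three}. For $N\geq12$ it follows from (a), as $1-\log2/\log12=0.721\ldots\,$. It remains to treat $N=2m-1$ with $3\leq m\leq6$. We use digits $(v,h)\in(\Z/N\Z)^2$ with \emph{level} $h\in\{0,\dots,m+1\}$ and $v\in B_h$, where
\[
 B_1=\dots=B_{m-1}=\{1,\dots,m\},\qquad B_0=\{v:2v\notin B_1\},\qquad B_m=B_{m+1}=\{0\}.
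\]
There are $m(m-1)+(m-1)+2=m^2+1$ digits. Each $B_h$ is an arithmetic progression with at most $m$ terms and invertible difference. Order the digits by level, and within a level along this progression.

Suppose that $y+z=2x$ and that $x$ is not larger than $y$ or $z$. Then $h_y+h_z-2h_x$ lies in $[0,2m+2]$, so it equals $0$ or $N$. In the first case all three digits have the same level. Their indices in the progression then satisfy the same equation in $\Z$, and so $x=y=z$. In the second case there are two possibilities.
\begin{itemize}
\item We have $h_x=0$, and $\{h_y,h_z\}$ is $\{m-1,m\}$ or $\{m-2,m+1\}$. Then $v_y+v_z\in B_1$, whereas $2v_x\notin B_1$.
\item We have $h_x=1$ and $\{h_y,h_z\}=\{m,m+1\}$. Then $v_y+v_z=0$, whereas $2v_x\neq0$.
\end{itemize}
Both are impossible. Lemma~\ref{lem:digits} now gives $\nu(\Z/N\Z,-1)\geq\log(m^2+1)/\log N^2$. For $N=5,7,9,11$ this equals $\beta$, $0.727\ldots$, $0.741\ldots$ and $0.752\ldots$, respectively.
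\end{proof}

\subsection{Ratios of Large Degree}

The following observation lets us use good sets as successive digits.

\begin{lemma}\label{lem:filtration}
Let $R$ be a Noetherian domain and $\theta\in R$. Let $I$ be a non-zero proper ideal of finite index which is principal or maximal. Then $\nu(R/I^j,\theta)\geq\nu(R/I,\theta)$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Let $W'$ be a submodule of a finite module $W$, and let $A'\subseteq W'$ and $A''\subseteq W/W'$ be $\theta$-free. In each coset belonging to $A''$ choose a translate of $A'$. A $\theta$-triple in the union of these translates lies in a single coset and is therefore trivial. So $W$ has a $\theta$-free subset of size $|A'||A''|$.

Apply this repeatedly to the filtration of $(R/I^j)^n$ by powers of $I$. Each $I^h/I^{h+1}$ is a free $R/I$-module of finite rank: it has rank one if $I$ is principal, and it is a vector space if $I$ is maximal. Letting $n\to\infty$ proves the claim.
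\end{proof}

\begin{lemma}\label{lem:extension}
Let $\lambda$ have degree $d\geq2$ over $\F_q$.
\begin{enumerate}[(a)]
\item For every $\lambda_0\in\F_q\setminus\{0,1\}$ we have $\nu(\lambda)\geq(1-1/d)\,\nu(\lambda_0)$.
\item If $q=2$, then $\nu(\lambda)\geq(1-1/d)\log_2\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We only use field elements $f(\lambda)$ with $f\in\F_q[t]$ and $\deg f\leq d-2$. For a $\lambda$-triple of such elements, the polynomial $f_z-f_x-t(f_y-f_x)$ has degree less than $d$ and vanishes at $\lambda$. Hence $(f_x,f_y,f_z)$ is a $t$-triple in $\F_q[t]$.

(a) These polynomials are a system of representatives for $W=\F_q[t]/(t-\lambda_0)^{d-1}$. So each $t$-free subset of $W^n$ gives a $\lambda$-free subset of $\F_q(\lambda)^n$ of the same size. By Lemma~\ref{lem:filtration} we have $\nu(W,t)\geq\nu(\lambda_0)$.

(b) Let $D$ consist of the polynomials of degree at most $d-2$ with no two adjacent non-zero coefficients. Their number is a Fibonacci number, and $|D|\geq\varphi^{d-1}$. Let $x,y,z\in D^n$ have the same type and satisfy $z+ty=(1+t)x$ over $\F_2$. Each of the three vectors has the same total number $w$ of non-zero coefficients, and $(1+t)x$ has $2w$ of them. So no cancellation occurs on either side, and the identity holds in $\Z[t]^n$. Substituting $t=2$, which is injective on $D$, gives $z(2)+2y(2)=3x(2)$. Lemma~\ref{lem:digits} shows that $x=y=z$. Thus $\nu(\lambda)\geq\log|D|/\log 2^d$.
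\end{proof}

\subsection{Changing the Characteristic}

In this subsection we fix $\theta$ and write
\[
 P=P_\theta=\sum_{i=0}^eP_it^i,\qquad \|P\|=\sum_{i=0}^e|P_i|,\qquad R=\Z[\theta]\cong\Z[t]/(P).
\]
The ring $R$ is an infinite Noetherian domain, and $R/uR$ is finite for every $u\neq0$. Indeed, $uR$ contains a non-zero integer, and $R/\ell R$ is finite for every prime $\ell$ because $P$ is primitive.

We first lift a large part of a finite field to $R$.

\begin{lemma}\label{lem:lift}
Let $\lambda$ be a reduction of $\theta$, and let $\F_p(\lambda)=\F_q$. There are a set $D\subseteq\F_q$ and an injective map $\psi\colon D\to R$, taking $\lambda$-triples to $\theta$-triples, such that
\[
 |D|\geq\frac{q}{2^{e+1}\|P\|}\qquad\text{and}\qquad|\psi(D)-\psi(D)|\leq q .
\]
\end{lemma}

\begin{proof}
Let $\Tr$ be the trace from $\F_q$ to $\F_p$. For $x\in\F_q$ and $0\leq i\leq e$, let $X_i(x)\in\{0,\dots,p-1\}$ represent $\Tr(\lambda^ix)$. Since $P(\lambda)=0$, the number $\frac1p\sum_iP_iX_i(x)$ is an integer. It lies in a fixed interval of length less than $\|P\|$, so it takes at most $\|P\|$ values. Classify $x$ by this integer and by the $e+1$ bits $\lfloor2X_i(x)/p\rfloor$, and let $D$ be a largest class. Then $D$ has the stated size.

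Write $P(t)=(t-\theta)\sum_{i=0}^{e-1}Q_it^i$, so that $Q_i=\sum_{j>i}P_j\theta^{j-i-1}\in R$, and define
\[
 \psi(x)=\sum_{i=0}^{e-1}Q_iX_i(x).
\]
The $Q_i$ are linearly independent over $\Q$, since they are polynomials in $\theta$ of the distinct degrees $e-1,\dots,0$. As $P$ is non-zero modulo $p$, the elements $1,\lambda,\dots,\lambda^{e-1}$ span $\F_q$ over $\F_p$. Hence $X_0(x),\dots,X_{e-1}(x)$ determine $x$, and $\psi$ is injective.

For $x,y\in D$, the difference $U_i=X_i(y)-X_i(x)$ is the unique representative of $\Tr(\lambda^i(y-x))$ in $(-p/2,p/2)$. So $\psi(y)-\psi(x)$ depends only on $y-x$, which bounds the difference set. The choice of $D$ also gives $\sum_iP_iU_i=0$. If $z\in D$ satisfies $z-x=\lambda(y-x)$, then the same uniqueness shows that $X_i(z)-X_i(x)=U_{i+1}$ for $0\leq i<e$. Therefore
\[
 \psi(z)-\psi(x)-\theta\bigl(\psi(y)-\psi(x)\bigr)
 =\sum_{i=0}^{e-1}Q_i(U_{i+1}-\theta U_i)=\sum_{i=0}^eP_iU_i=0. \qedhere
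\]
\end{proof}

Next we pass from $R$ to a finite quotient, which may have any characteristic. The set $\psi(D)$ can have an awkward shape, so we use a random linear map, for which only the size of the difference set matters.

\begin{lemma}\label{lem:hash}
Let $I$ be a non-zero proper ideal of $R$ which is principal or maximal, and put $\nu=\nu(R/I,\theta)$. Let $E\subseteq R$ be finite and non-empty, and let $a_n$ be the largest size of a $\theta$-free subset of $E^n$. Then
\[
 \liminf_{n\to\infty}\frac{\log a_n}{n}\geq\log|E|-(1-\nu)\log|E-E| .
\]
\end{lemma}

\begin{proof}
We may assume that $|E|\geq2$. Let $B$ be the maximum of $|R/uR|$ over the non-zero $u\in E-E$. By Krull's intersection theorem, $|R/I^j|\to\infty$ as $j\to\infty$. Fix $j$ such that $W=R/I^j$ has more than $B$ elements. For non-zero $u\in E-E$, the submodule $uW$ has index at most $B$ in $W$. Consequently, a uniformly random $R$-linear map $R^n\to W$ vanishes at a given non-zero vector of $(E-E)^n$ with probability at most $B/|W|$. Put
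\[
 m=\Bigl\lfloor\frac{n\log|E-E|}{\log(|W|/B)}\Bigr\rfloor+1 .
\]
Then $|E-E|^n(B/|W|)^m<1$, so some $R$-linear map $g\colon R^n\to W^m$ is injective on $E^n$.

By Lemma~\ref{lem:filtration}, the module $W^m$ has a $\theta$-free subset of density at least $|W|^{-(1-\nu)m-o(m)}$. By averaging, some translate of it contains at least this proportion of $g(E^n)$. Its preimage in $E^n$ is $\theta$-free, and hence
\[
 \liminf_{n\to\infty}\frac{\log a_n}{n}\geq\log|E|-(1-\nu)\log|E-E|\cdot\frac{\log|W|}{\log(|W|/B)} .
\]
Now let $j\to\infty$.
\end{proof}

\begin{proposition}\label{prop:transfer}
\begin{enumerate}[(a)]
\item If $\lambda$ is a reduction of $\theta$ and $\F_p(\lambda)=\F_q$, then
\[
 \nu(\lambda)\geq\tau(\theta)-\frac{\log(2^{e+1}\|P\|)}{\log q}.
\]
\item For every non-zero proper principal ideal $I$ of $R$ we have $\tau(\theta)\geq\nu(R/I,\theta)$.
\item If $\theta$ has a real conjugate, then $\tau(\theta)=1$.
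\end{enumerate}
\end{proposition}

\begin{proof}
Take $D$ and $\psi$ from Lemma~\ref{lem:lift}, and put $E=\psi(D)$. The preimage of a $\theta$-free subset of $E^n$ is a $\lambda$-free subset of $D^n$. So Lemma~\ref{lem:hash} gives
\begin{equation}\label{eq:transfer}
 \nu(\lambda)\geq\nu(R/I,\theta)-\frac{\log(2^{e+1}\|P\|)}{\log q}
\end{equation}
for every ideal $I$ as in that lemma. Each reduction $\lambda'$ of $\theta$ defines a maximal ideal $I$ with $\nu(R/I,\theta)=\nu(\lambda')$. Taking the supremum over $\lambda'$ proves (a).

The number $\theta$ has a reduction in every sufficiently large characteristic. Letting $p\to\infty$ in~\eqref{eq:transfer} proves (b).

If $\theta$ has a real conjugate, then $R$ embeds in $\R$, and Lemma~\ref{lem:digits} applies to $E$. This gives $\nu(\lambda)\geq\log|D|/\log q$, which tends to $1$ as $p\to\infty$.
\end{proof}

\subsection{Choosing a Small Polynomial}

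Every ratio is either of large degree or a reduction of an algebraic number for which the error in Proposition~\ref{prop:transfer} is small.

\begin{lemma}\label{lem:small}
There is an absolute constant $C\geq1$ with the following property. Let $\lambda\neq0,1$ and $\F_p(\lambda)=\F_q$, where $q=p^d$. Then at least one of the following holds:
\begin{enumerate}[(i)]
\item $d\geq2$ and $d\geq\sqrt{\log q}$;
\item $\lambda$ is a reduction of some $\theta$ with $\nu(\lambda)\geq\tau(\theta)-C/\sqrt{\log q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=\lceil\sqrt{\log q}\,\rceil$ and $H=\lfloor q^{1/(k+1)}\rfloor$. Then $H<q$ and $\log H\leq\sqrt{\log q}$. There are more than $q$ polynomials of degree at most $k$ with coefficients in $\{0,\dots,H\}$, so two of them agree at $\lambda$. Their difference $F\in\Z[t]$ is non-zero, vanishes at $\lambda$ and has coefficients of absolute value at most $H$. Some irreducible factor $P$ of $F$ in $\Z[t]$ vanishes at $\lambda$.

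If $P$ is constant, then $P=\pm p$ and $p\leq H$. This gives (i).

Otherwise $P=\pm P_\theta$ for some $\theta$, and $\theta\neq0,1$ because $\lambda\neq0,1$. Let $e=\deg P\leq k$. The standard inequalities for the Mahler measure $M$ (see~\cite[Section~1.6]{bombieri-gubler}) give
\[
 \|P\|\leq2^eM(P)\leq2^eM(F)\leq2^e\|F\|\leq2^k(k+1)H .
\]
Hence $\log(2^{e+1}\|P\|)=O(\sqrt{\log q})$, and Proposition~\ref{prop:transfer}(a) gives (ii).
\end{proof}

\section{Proofs of Theorems~\ref{thm:local} and~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $P=P_\theta$ have degree $e$. Let $b\geq1$ be an integer with $N=|P(-b)|\geq2$. Then $\Z[\theta]/(\theta+b)\cong\Z/N\Z$, and $\theta$ maps to $-b$. By Proposition~\ref{prop:transfer}(b) and Lemma~\ref{lem:cyclic}(a),
\begin{equation}\label{eq:specialise}
 \tau(\theta)\geq\nu(\Z/N\Z,-b)\geq1-\frac{\log(b+1)}{\log|P(-b)|}.
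\end{equation}
We show that $\tau(\theta)\geq\beta$ by distinguishing three cases. They cover all $\theta$, since a polynomial of odd degree has a real root.

\medskip\noindent\textbf{Case 1: $\theta$ has a real conjugate.}
Here $\tau(\theta)=1$ by Proposition~\ref{prop:transfer}(c).

\medskip\noindent\textbf{Case 2: $e\geq4$.}
Letting $b\to\infty$ in~\eqref{eq:specialise} gives $\tau(\theta)\geq1-1/e\geq3/4$.

\medskip\noindent\textbf{Case 3: $\theta$ is imaginary quadratic.}
Write
\[
 P(t)=a_0(1-t)+a_1t+a_\infty t(t-1).
\]
The integers $a_0=P(0)$, $a_1=P(1)$ and $a_\infty$ are positive and have greatest common divisor $1$. Moreover,
\[
 P(-1)=2a_0+2a_\infty-a_1 .
\]
Replacing $\theta$ by $1-\theta$ exchanges $a_0$ and $a_1$, and replacing it by $1/\theta$ exchanges $a_0$ and $a_\infty$. By~\eqref{eq:symmetry} we may therefore permute the three integers freely. In view of the first inequality in~\eqref{eq:specialise} and Lemma~\ref{lem:cyclic}(b), it is enough to find a permutation for which $P(-1)$ is an odd number $\geq3$ or is at least $12$.

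Let $u\leq v\leq w$ be the three integers, and first take $a_1=u$. Then $P(-1)=2v+2w-u\geq3u\geq3$. We are done unless this number is even and at most $10$. In that event $u=2$ and $v+w\leq6$, so coprimality leaves only $(u,v,w)=(2,2,3)$ and $(2,3,3)$. Taking $a_1=3$ instead gives $P(-1)=5$ and $P(-1)=7$, respectively.

\medskip
Now suppose that $\tau(\theta)<1-\varepsilon$. By~\eqref{eq:specialise} we have $|P(-b)|\leq(b+1)^{1/\varepsilon}$ for all $b\geq1$. Hence $e\leq1/\varepsilon$. The polynomial $P$ is determined by the integers $P(-1),\dots,P(-e-1)$, which are bounded in terms of $\varepsilon$. This leaves finitely many $\theta$ and completes the proof of (a).

For (b), if $\lambda\in\F_p$ is a reduction of $\theta$, then $\mu(p)\leq\nu(\lambda)\leq\tau(\theta)$. Thus $\mu(p)\leq\tau_p$. Conversely, every $\lambda\in\F_p\setminus\{0,1\}$ has $d=1$ in Lemma~\ref{lem:small}. So alternative (ii) holds, and $\nu(\lambda)\geq\tau_p-C/\sqrt{\log p}$. Theorem~\ref{thm:min} gives the lower bound for $\mu(p)$.
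\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda\neq0,1$ generate a field with $Q=p^d$ elements. We claim that
\begin{equation}\label{eq:single}
 \nu(\lambda)\geq
 \begin{cases}
  \beta-C/\sqrt{\log Q}&\text{if $p$ is odd},\\
  (1-1/d)\log_2\varphi&\text{if $p=2$}.
 \end{cases}
\end{equation}
The second line is Lemma~\ref{lem:extension}(b). For odd $p$ we apply Lemma~\ref{lem:small}. In alternative (i), Lemma~\ref{lem:extension}(a) with $\lambda_0=-1\in\F_p$ and Lemma~\ref{lem:cyclic}(b) give $\nu(\lambda)\geq(1-1/d)\beta\geq\beta-1/\sqrt{\log Q}$. In alternative (ii) we use $\tau(\theta)\geq\beta$. This proves~\eqref{eq:single}.

(a) Both $\beta$ and $\log_2\varphi$ exceed $0.69$. So there is an absolute constant $Q_0$ such that $\nu(\lambda)\geq0.69$ whenever $Q>Q_0$. If $Q\leq Q_0$, then $\nu(\lambda)\geq\mu(Q)$, and by~\eqref{eq:edel} each of these finitely many values exceeds $2/3$. Thus $\inf_\lambda\nu(\lambda)>2/3$, where $\lambda\neq0,1$ ranges over all finite fields. Now apply Theorem~\ref{thm:min}.

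(b) This follows from~\eqref{eq:single} and Theorem~\ref{thm:min}, because $Q\geq p$.

(c) Theorem~\ref{thm:min} gives $\mu(q^k)\leq\mu(q)$. An element $\lambda\neq0,1$ of $\F_{q^k}$ either lies in $\F_q$, in which case $\nu(\lambda)\geq\mu(q)$, or has degree at least $\ell$ over $\F_q$. In the latter case Lemma~\ref{lem:extension}(a) gives $\nu(\lambda)\geq(1-1/\ell)\mu(q)$. Similarly, every $\lambda\neq0,1$ in $\F_{2^k}$ has degree at least $\ell$ over $\F_2$, and Lemma~\ref{lem:extension}(b) applies. Both lower bounds now follow from Theorem~\ref{thm:min}.
\end{proof}

\section{Isosceles Right Triangles}\label{sec:triangles}

We do not know whether $\mu(p)\to1$ as $p$ runs through all primes. By Theorem~\ref{thm:local}, this holds if and only if $\tau(\theta)=1$ for every $\theta$ without a real conjugate. Already the case $\theta=i=\sqrt{-1}$ is an open problem in plane geometry.

Let $T(n)$ be the largest size of a subset of $\{0,\dots,n-1\}^2$ containing no isosceles right triangle, in any orientation. Improving on K\'arolyi and Solymosi~\cite{karolyi-solymosi}, Korsky~\cite{korsky} proved $T(n)\geq n^{2\log_53-o(1)}$, where $2\log_53=1.365\ldots\,$.

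\begin{proposition}
We have $T(n)=n^{2\tau(i)+o(1)}$. Consequently $T(n)\geq n^{\log_510-o(1)}$, where $\log_510=1.430\ldots$, and $T(n)\geq n^{2\mu(p)-o(1)}$ for every prime $p\equiv1\bmod4$.
\end{proposition}

\begin{proof}
Identify $\Z^2$ with $\Z[i]$. A set has no isosceles right triangle if and only if it is $i$-free. For three points of the $n\times n$ grid, the real and imaginary parts of $z-x-i(y-x)$ have absolute value less than $2n$. So an $i$-free subset of the grid maps injectively to an $i$-free subset of $\Z[i]/(2n)$. Proposition~\ref{prop:transfer}(b) then gives $T(n)\leq(4n^2)^{\tau(i)}$.

Conversely, let $\lambda$ be a reduction of $i$, and let $E$ be the $L\times L$ grid, so that $|E-E|\leq4L^2$. By Lemma~\ref{lem:hash}, the set $E^m$ has an $i$-free subset of size at least $(L^{2\nu(\lambda)}/4)^m\exp(-o(m))$. The map $(x_0,\dots,x_{m-1})\mapsto\sum_jx_j(2L)^j$ sends it injectively into the grid of side $(2L)^m$. The image is $i$-free, by the above bound on real and imaginary parts applied to each digit. Since $T$ is non-decreasing,
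\[
 \liminf_{n\to\infty}\frac{\log T(n)}{\log n}\geq\frac{2\nu(\lambda)\log L-\log4}{\log(2L)} .
\]
Let $L\to\infty$ and take the supremum over $\lambda$. The two consequences follow from Theorem~\ref{thm:local}.
\end{proof}

In particular, a power saving $T(n)\leq n^{2-c}$ for large $n$ would give $\mu(p)\leq1-c/2$ for all primes $p\equiv1\bmod4$. For large $p$ this would be much stronger than the bound of Ellenberg and Gijswijt.

\end{document}
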